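# Solving diagonally constrained SDPs with $\widetilde\Theta(\varepsilon^{-3/2})$ matrix–vector products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized low-rank method for maximizing $\langle A,X\rangle$ over positive semidefinite $X$ with unit diagonal. For any symmetric $A$, it uses $\widetilde O(\varepsilon^{-3/2})$ matrix–vector products. It returns a Burer–Monteiro factor of rank $O(1/\varepsilon)$ and a feasible dual solution, with duality gap at most $\varepsilon$ times the range of the objective. For input size $m$, the running time is $\widetilde O(m\varepsilon^{-3/2})$. This removes a factor of the dimension from the global guarantee of Erdogdu, Ozdaglar, Parrilo and Vanli, and improves the $\widetilde O(m\varepsilon^{-7/2})$ bound of Lee and Padmanabhan. We also prove that every randomized algorithm needs $\Omega(\varepsilon^{-3/2})$ products, so the exponent is optimal in this model.

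## 1. Introduction

For symmetric $A\in\mathbb R^{n\times n}$, define
$$\mathcal E_n=\{X\succeq0:X_{ii}=1\ \forall i\},\qquad \mathrm{SDP}(A)=\max_{X\in\mathcal E_n}\langle A,X\rangle,\qquad \mathrm{Rg}(A)=\mathrm{SDP}(A)+\mathrm{SDP}(-A).$$
The Burer–Monteiro problem [1] maximizes $f_A(\sigma)=\langle A,\sigma\sigma^\top\rangle$ over the set $\mathcal M_r$ of $n\times r$ matrices with unit rows. Every diagonal $D\succeq A$ is a dual solution, and $f_A(\sigma)\le \mathrm{SDP}(A)\le\operatorname{tr}D$.

We write $m=n+\operatorname{nnz}(A)$, $\|A\|_{1,1}=\sum_{ij}|A_{ij}|$ and $\|A\|_1=\max_j\sum_i|A_{ij}|$. Unmarked norms are Euclidean or operator norms, and $M_i$ is the $i$th row of $M$. A *product* is one evaluation $v\mapsto Av$. The notation $\widetilde O$ hides polylogarithmic factors. We work in exact real arithmetic with square roots and with uniform and Gaussian samples.

### Previous results

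**Burer–Monteiro methods.** Mei, Misiakiewicz, Montanari and Oliveira [2] proved that second-order critical points in rank $r$ are within $\mathrm{Rg}(A)/(r-1)$ of the optimum. Erdogdu, Ozdaglar, Parrilo and Vanli [3, §4] combined block-coordinate maximization (BCM) with Lanczos steps. For $A\succeq0$, their method reaches the ratio $1-2/(r-1)$ in
$$O(nr^2\omega^2)\ \text{epochs},\qquad \omega=n\|A\|_1/\mathrm{SDP}(A)\ge1.$$
An epoch costs as much as $r$ products, so their time bound is of order at least $mnr^3$.

**Nearly linear time.** The method of Arora and Kale [4] achieves additive error $\varepsilon\|A\|_{1,1}$ in time $\widetilde O(m\varepsilon^{-9/2})$, as analyzed in [5]. Lee and Padmanabhan [5] improved this to $\widetilde O(m\varepsilon^{-7/2})$, with an implicitly represented solution. To our knowledge, theirs is the best previous nearly linear bound. The general solvers [6–8] have exponent at least $5/2$ in their own, differently normalized, accuracy parameters.

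### New results

**Theorem 1.** Let $A$ be symmetric, let $\varepsilon,\delta\in(0,\frac12]$, and put $L=\ln(2n/(\varepsilon\delta))$. There is a randomized algorithm that uses $O(\varepsilon^{-3/2}L^8)$ products and $O(n\varepsilon^{-3/2}L^8)$ other operations. With probability at least $1-\delta$, it returns $\sigma\in\mathcal M_{\lceil80/\varepsilon\rceil}$ and a diagonal $D\succeq A$ such that
$$\operatorname{tr}D-f_A(\sigma)\le\varepsilon\,\mathrm{Rg}(A).$$

We have $\mathrm{Rg}(A)\le2\|A\|_{1,1}$, so Theorem 1 improves [5] by a factor $\varepsilon^{-2}$, under a stronger error criterion. It also covers the constraints $X_{ii}\le1$ used there: apply it to $\frac14\left(\begin{smallmatrix}A&A\\A&A\end{smallmatrix}\right)$ and take the vectors $(\sigma_i+\sigma_{n+i})/2$.

If $A\succeq0$, then $\mathrm{Rg}(A)\le\mathrm{SDP}(A)$, so the error is relative. This includes the Max-Cut relaxation. The error is also relative for the bipartite Grothendieck SDP, where $\mathrm{Rg}(A)=2\,\mathrm{SDP}(A)$.

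In the setting of [3] we obtain the following.

**Corollary 2.** For $A\succeq0$ and any $r\ge1$, one can find, with high probability, a point $\sigma\in\mathcal M_r$ with $f_A(\sigma)\ge(1-1/r)\,\mathrm{SDP}(A)$ in time $\widetilde O(mr^{3/2}+nr^2)$.

The number of products in Theorem 1 is optimal up to logarithmic factors.

**Theorem 3.** There are absolute constants $c,\varepsilon_0>0$ with the following property. Let $\varepsilon\le\varepsilon_0$ and $n\ge\varepsilon^{-6}$. Suppose a randomized algorithm accesses $A$ only through at most $q$ adaptive products. Suppose that for every $A\succeq0$, with probability at least $2/3$, it outputs $X\in\mathcal E_n$ with $\langle A,X\rangle\ge(1-\varepsilon)\mathrm{SDP}(A)$. Then $q\ge c\,\varepsilon^{-3/2}$.

Our algorithm is a new one, and we make no claim about the rate of plain BCM. We have not optimized constants or logarithms. The hard instances in Theorem 3 are positive semidefinite matrices, not graph Laplacians.

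### Method

We maintain a feasible dual solution whose entries are essentially the row norms of $AZ$, for a factor $Z$. Each round appends polylogarithmically many columns to $Z$. These create enough slack to shrink the whole dual solution by a factor $1-\widetilde\Omega(\varepsilon)$.

The new columns come from a nonlinear inverse iteration with a random start. Its iterates stay bounded, so its expected Jacobian is bounded. We show that this forces slack in all directions at once. There are $\widetilde O(1/\varepsilon)$ rounds, and each costs $\widetilde O(\varepsilon^{-1/2})$ products.

The sum-of-norms formulation goes back to Nesterov (see [9]). Shrinking a factor and appending columns is familiar from Frank–Wolfe methods [10]. Other borrowed tools are credited where they are used.

## 2. Row normalization and rank reduction

In this section $A\succeq0$. For any $Z\in\mathbb R^{n\times k}$, put
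$$F_A(Z)=2\sum_i\|(AZ)_i\|-\langle Z,AZ\rangle .$$
Let $\sigma(Z)\in\mathcal M_k$ have rows $(AZ)_i/\|(AZ)_i\|$, with an arbitrary unit vector when $(AZ)_i=0$. This is a simultaneous form of the BCM update.

**Lemma 4.** For all $c>0$, we have $f_A(\sigma(Z))\ge F_A(cZ)$. Suppose further that a random $\Omega\in\mathbb R^{k\times r}$ satisfies $\mathbb E\,\Omega\Omega^\top=I$ and $\mathbb E\|\Omega^\top g\|\ge c\|g\|$ for all $g$. Then
$$\mathbb E f_A(\sigma(Z\Omega))\ge c^2F_A(Z).$$

*Proof.* For the first claim, expand $\langle\sigma(Z)-cZ,\,A(\sigma(Z)-cZ)\rangle\ge0$. The second follows from the first, since
$$\mathbb EF_A(cZ\Omega)\ge2c^2\sum_i\|(AZ)_i\|-c^2\langle Z,AZ\rangle.\qquad\square$$

Hölder's inequality gives, for a random variable $\xi\ge0$ with $\mathbb E\xi=1$,
$$(\mathbb E\sqrt\xi)^2\ge1/\mathbb E\xi^2.\tag{1}$$
We use two choices of $\Omega$.

**Sparse signs** [11]. Independently in each row, put one random sign in a uniformly random position. For unit $g$, the variable $\xi=\|\Omega^\top g\|^2$ has mean $1$, and
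$$\mathbb E\xi^2=1+\tfrac2r\sum_{a\ne b}g_a^2g_b^2\le1+\tfrac2r.$$
By (1), we may take $c^2=r/(r+2)$. Computing $AZ\Omega$ from $AZ$ takes $O(n(k+r))$ operations.

**Gaussian entries.** With independent $N(0,1/r)$ entries, we may take $c^2=\mu_r^2/r$, where $\mu_r=\mathbb E\chi_r$. This is the rounding ratio of Briët, de Oliveira Filho and Vallentin [12]. It is at least $1-1/(2r)$. Indeed, $\mu_{r+2}=\mu_r(r+1)/r$ shows that $\mu_r^2/(r-\frac12)$ decreases under $r\mapsto r+2$, and its limit is $1$.

## 3. The core algorithm

In Sections 3 and 4 we assume $\eta I\preceq A\preceq I$ for a known $\eta>0$, and write $\ell=\ln(2n/(\eta\varepsilon\delta))$. Section 5 removes this assumption.

**Proposition 5.** With $O(\varepsilon^{-3/2}\ell^7)$ products and $O(n\varepsilon^{-3/2}\ell^7)$ other operations, one can compute a diagonal $D$, a matrix $Z$ with $O(\ell^5/\varepsilon)$ columns, and $AZ$. With probability at least $1-\delta$,
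$$D\succeq A\qquad\text{and}\qquad F_A(Z)\ge(1-\varepsilon)\operatorname{tr}D.$$

Set
$$T=\Big\lceil\log_2\frac{28n}{\sqrt\eta}\Big\rceil,\quad \rho=\frac{\varepsilon}{2400T},\quad\theta=\frac{\rho}{16T},\quad K=\Big\lceil\frac1\theta\ln\frac8{\eta\varepsilon}\Big\rceil,\quad N=\Big\lceil32\ln\frac{nK}\delta\Big\rceil .$$
Note that $150\rho^2=\varepsilon\theta$. Define
$$\varphi(x)=\frac23x+\frac13\,\frac{x}{\sqrt{1+x^2}},$$
applied to vectors entrywise. For a vector $y$, write $Y=\operatorname{Diag}(y)$ and $s=\sum_iy_i$. We use the same convention for decorated symbols such as $\hat y,\hat Y,\hat s$.

**Algorithm.** Start with $y=\mathbf 1$ and with $Z$ empty. Repeat the following round $K$ times.

1. Perform $N$ independent runs. In each run, draw $z_0$ uniformly from $[-\sqrt\rho,\sqrt\rho]^n$. For $t=1,\dots,T$, solve
$$(1+\rho)z_t=\varphi(Y^{-1}Az_t)+2\rho z_{t-1}\tag{2}$$
to the accuracy specified in §4.3.
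2. Let $V$ have the $NT$ columns $z_t/\sqrt{NT}$, for $1\le t\le T$ and all runs. Put $\hat y_i=\sqrt{y_i^2+\|(AV)_i\|^2}$.
3. Set $y\leftarrow(1-\theta)\hat y$ and $Z\leftarrow(1-\theta)[Z,\ V]$.

Return $Z$ and $AZ$. As $D$, return the matrix $Y$ of least trace produced in step 3. The scalar factors on the columns of $Z$ need only be applied once, at the end.

Call $y$ *admissible* if $Y\succeq A$ and $s\le4n$. In that case $y_i\ge\eta$ for all $i$.

**Lemma 6 (one round).** A round can be implemented with $O(NT\rho^{-1/2}\ell)$ products and $O(n)$ other operations per product. If $y$ is admissible, then with probability at least $1-ne^{-N/32}$ both of the following hold:

- **(a)** $A\preceq(1-\theta)\hat Y$.
- **(b)** $\langle V,AV\rangle\le2(\hat s-s)+150\rho^2s$.

We prove the lemma in Section 4.

*Proof of Proposition 5.* Let $y^k,s_k,Z^k$ be the values after $k$ rounds, and let $\tau_k=(1-\theta)^k$. By induction,
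$$(y_i^k)^2=\tau_k^2+\|(AZ^k)_i\|^2.\tag{3}$$
Put $P_k=\langle Z^k,AZ^k\rangle$ and $H_k=2s_k-P_k$. Initially $y^0$ is admissible and $H_0\ge0$.

Suppose that $y^k$ is admissible, that $H_k\ge0$, and that (a) and (b) hold in the next round. Then $Y^{k+1}\succeq A$ by (a). By (b),
$$\begin{aligned}H_{k+1}&\ge2(1-\theta)\hat s-(1-\theta)^2\big(P_k+2\hat s-2s_k+\varepsilon\theta s_k\big)\\&=(1-\theta)^2H_k+2\theta s_{k+1}-\varepsilon\theta(1-\theta)^2s_k\\&\ge(1-\theta)^2H_k+2\theta(1-\varepsilon/2)\,s_{k+1}.\end{aligned}\tag{4}$$
The last line uses $s_{k+1}\ge(1-\theta)s_k$.

In particular $H_{k+1}\ge0$, that is, $P_{k+1}\le2s_{k+1}$. By (3) and $A^2\preceq A$,
$$s_{k+1}\le n+\sqrt n\,\|AZ^{k+1}\|_F\le n+\sqrt{2ns_{k+1}}\le2n+s_{k+1}/2.$$
Thus $y^{k+1}$ is admissible. Since $ne^{-N/32}\le\delta/K$, properties (a) and (b) hold in all rounds with probability at least $1-\delta$.

On this event, unrolling (4) gives $H_K\ge(1-\varepsilon/2)(1-\tau_K^2)\operatorname{tr}D$. By (3), $F_A(Z^K)\ge H_K-2n\tau_K$. Since $\tau_K\le\eta\varepsilon/8$ and $\operatorname{tr}D\ge n\eta$, we get $F_A(Z^K)\ge(1-\varepsilon)\operatorname{tr}D$.

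The cost bounds follow from $T,N=O(\ell)$, $\rho^{-1}=O(\ell/\varepsilon)$ and $K=O(\ell^3/\varepsilon)$. $\square$

## 4. Proof of Lemma 6

Fix an admissible $y$. Let $B=A^{1/2}$, which is used only in the analysis. For a positive diagonal matrix $D$,
$$A\preceq D\iff BD^{-1}B\preceq I,\tag{5}$$
because both sides say $\|D^{-1/2}B\|\le1$.

We need three scalar inequalities. Put $p=(1+x^2)^{-1/2}$ and $e(x)=x^2-x\varphi(x)=x^2(1-p)/3\ge0$. Then
$$p\le\varphi'(x)\le1,\tag{6}$$
$$x^2\le2\big(\sqrt{1+x^2}-1\big)+3e(x),\tag{7}$$
$$x^2\le24\rho+\frac{e(x)}{2\rho}.\tag{8}$$
For (6), use $\varphi'=(1+1+p^3)/3$ and the AM–GM inequality. For (7), use $x^2-3e(x)=x^2p=(\sqrt{1+x^2}-1)(1+p)$. For (8), we may assume $x^2>24\rho$. Since $24\rho\le1$, we then have $1-p\ge\frac{x^2}{2(1+x^2)}\ge6\rho$, so $e(x)\ge2\rho x^2$.

For $w\in\mathbb R^n$, write $x=x(w)=Y^{-1}Bw$. Let $\Phi$ be an antiderivative of $\varphi$, and define
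$$\Psi_b(w)=\frac{1+\rho}2\|w\|^2-\sum_iy_i\Phi(x_i)-2\rho\langle b,w\rangle.$$
Its derivatives are
$$\nabla\Psi_b(w)=(1+\rho)w-B\varphi(x)-2\rho b,\qquad\nabla^2\Psi_b(w)=(1+\rho)I-M(w),$$
where $M(w)=B\operatorname{Diag}(\varphi'(x_i)/y_i)B$. By (5) and (6), $0\preceq M(w)\preceq I$.

Hence $\Psi_b$ is $\rho$-strongly convex and $2$-smooth. By the implicit function theorem, its minimizer $\mathcal G(b)$ is a smooth function of $b$, with Jacobian
$$\mathcal G'(b)=2R(\mathcal G(b)),\qquad\text{where } R(w)=\rho\big((1+\rho)I-M(w)\big)^{-1}.$$
Diagonalizing $M(w)$ shows that
$$0\preceq R(w)\preceq I,\qquad I-R(w)\preceq\rho^{-1}(I-M(w)).\tag{9}$$
With $w_t=Bz_t$, equation (2) says exactly that $w_t=\mathcal G(w_{t-1})$.

In §4.1 and §4.2 we assume that (2) is solved exactly. The symbol $\operatorname{avg}$ denotes the average over the $NT$ iterates. Since $(Az_t)_i=y_i\,x_i(w_t)$, we have
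$$\hat y_i=y_i\sqrt{1+\operatorname{avg}x_i^2},\qquad\langle V,AV\rangle=\operatorname{avg}\|w\|^2.\tag{10}$$

### 4.1 The iterates are bounded

Let $w=\mathcal G(b)$. Take the inner product of $\nabla\Psi_b(w)=0$ with $w$, and use $2\langle b,w\rangle\le\|b\|^2+\|w\|^2$. This gives
$$\Big(\|w\|^2-\sum_iy_ix_i^2\Big)+\sum_iy_ie(x_i)\le\rho\|b\|^2.\tag{11}$$
Both terms on the left are nonnegative, the first by (5). Combining (11) with (8) yields
$$\|w\|^2\le24\rho s+\|b\|^2/2.$$
Also $\|w_0\|^2\le z_0^\top Yz_0\le\rho s$. Therefore, for every $z_0$ in the closed cube and every $t$,
$$\|w_t\|^2\le48\rho s.\tag{12}$$

Next, (7), (11) and (12) give, for $t\ge1$,
$$\|w_t\|^2\le2\sum_iy_i\Big(\sqrt{1+x_i(w_t)^2}-1\Big)+144\rho^2s.$$
Averaging, and using (10) and concavity of the square root, we obtain
$$\langle V,AV\rangle\le2(\hat s-s)+144\rho^2s.\tag{13}$$

### 4.2 Boundedness forces dual slack

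The following is a form of Gao's quantum union bound [13]. The proof follows O'Donnell and Venkateswaran [14].

**Lemma 7.** Let $R_1,\dots,R_T$ be symmetric with $0\preceq R_t\preceq I$, and let $\Pi=R_T\cdots R_1$. Then
$$I-\tfrac12(\Pi+\Pi^\top)\preceq2\sum_t(I-R_t).$$

*Proof.* Fix a unit vector $v=v_0$. Put $v_t=R_tv_{t-1}$ and $d=1-\langle v,v_T\rangle\ge0$. Then $d=\sum_tv^\top(I-R_t)v_{t-1}$, so Cauchy–Schwarz gives
$$d^2\le\Big(\sum_tv^\top(I-R_t)v\Big)\Big(\sum_tv_{t-1}^\top(I-R_t)v_{t-1}\Big).$$
Since $I-R_t\preceq I-R_t^2$, the second factor is at most $1-\|v_T\|^2=2d-\|v-v_T\|^2\le2d$. Hence $d\le2\sum_tv^\top(I-R_t)v$. $\square$

Consider one run, and put $\Pi=R(w_T)\cdots R(w_1)$. The Jacobian of $z_0\mapsto w_T$ is $2^T\Pi B$. Integrating its $i$th column over the $i$th coordinate of $z_0$ gives
$$\mathbb E\,\frac{\partial w_T}{\partial z_{0,i}}=\frac1{2\sqrt\rho}\,\mathbb E\Big[w_T\big|_{z_{0,i}=\sqrt\rho}-w_T\big|_{z_{0,i}=-\sqrt\rho}\Big].$$
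By (12), this vector has norm at most $\sqrt{48s}$. Consequently,
$$\|\mathbb E\Pi\|\le2^{-T}\sqrt{48ns}\,\|B^{-1}\|\le2^{-T}\,\frac{14n}{\sqrt\eta}\le\frac12.$$
So the random matrix $S=I-\frac12(\Pi+\Pi^\top)$ satisfies $0\preceq S\preceq2I$ and $\mathbb ES\succeq I/2$.

We use the matrix Chernoff bound [15, Theorem 1.1] in the following form. If $S_j$ are independent $n\times n$ matrices with $0\preceq S_j\preceq2I$, and $\mu=\lambda_{\min}(\sum_j\mathbb ES_j)$, then
$$\Pr\Big[\lambda_{\min}\Big(\sum_jS_j\Big)\le\mu/2\Big]\le ne^{-\mu/16}.$$
Apply it to the $N$ runs, and then use Lemma 7 and (9). With probability at least $1-ne^{-N/32}$,
$$\frac14I\preceq\frac1N\sum_jS_j\preceq\frac{2T}\rho\big(I-\operatorname{avg}M(w)\big).$$
Thus $\operatorname{avg}M(w)\preceq(1-2\theta)I$.

By (6), convexity of $u\mapsto(1+u)^{-1/2}$, and (10),
$$\operatorname{avg}\varphi'(x_i)\ge(1+\operatorname{avg}x_i^2)^{-1/2}=y_i/\hat y_i.$$
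Hence $\operatorname{avg}M(w)\succeq B\hat Y^{-1}B$, and (5) gives
$$A\preceq(1-2\theta)\hat Y.\tag{14}$$

### 4.3 Solving (2) approximately

We minimize $\Psi_b$ by Nesterov's accelerated method with constant momentum [16, §2.2], started at $0$. After $j$ gradient evaluations, its iterate satisfies
$$\|w^{(j)}-\mathcal G(b)\|^2\le(1+2/\rho)\big(1-\sqrt{\rho/2}\big)^j\|\mathcal G(b)\|^2.$$
The method only forms fixed linear combinations of iterates and gradients. Moreover,
$$\nabla\Psi_{Bz'}(Bz)=B\big[(1+\rho)z-\varphi(Y^{-1}Az)-2\rho z'\big].$$
It can therefore be run in the $z$-coordinates, at one product and $O(n)$ operations per step.

Put $\zeta=\eta\rho\theta$ and $\xi=\zeta4^{-T}/\sqrt n$. Starting from $\tilde w_0=w_0$, we use $O(\rho^{-1/2}\ell)$ steps per equation to obtain
$$\|\tilde w_t-\mathcal G(\tilde w_{t-1})\|\le\xi\,\|\mathcal G(\tilde w_{t-1})\|.$$
The map $\mathcal G$ is $2$-Lipschitz by (9), and $\|w_t\|\le\sqrt s\le2\sqrt n$ by (12). So the errors $d_t=\|\tilde w_t-w_t\|$ satisfy $d_t\le2\sqrt n\,\xi+4d_{t-1}$. It follows that $d_t\le\zeta$ for all $t\le T$.

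Let $\tilde V,\tilde y$ be the computed versions of $V,\hat y$. Then $\|A(\tilde V-V)\|_F\le\|B(\tilde V-V)\|_F\le\zeta$, and so
$$|\tilde y_i-\hat y_i|\le\zeta\le\rho\theta y_i.$$
Since $y_i\le\tilde y_i$, this gives $\hat Y\preceq(1+\theta)\tilde Y$. With (14), we get $A\preceq(1-\theta)\tilde Y$, which is (a).

It also gives $\hat s\le\tilde s+\rho^2s$. Since $\|BV\|_F\le\sqrt s$ and $\zeta\le\rho^2\sqrt s$, we have $\|B\tilde V\|_F^2\le\|BV\|_F^2+3\rho^2s$. With (13),
$$\langle\tilde V,A\tilde V\rangle\le2(\tilde s-s)+149\rho^2s,$$
which implies (b). This proves Lemma 6. $\square$

## 5. Proofs of Theorem 1 and Corollary 2

**Step 1: the case $\eta I\preceq A\preceq I$.** Apply Proposition 5 with parameters $\varepsilon/8$ and $\delta/2$. Then apply Lemma 4 with sparse signs and $r=\lceil16/\varepsilon\rceil$.

The gap $\operatorname{tr}D-f_A(\sigma)$ is nonnegative and has expectation at most $\frac\varepsilon4\operatorname{tr}D$. By Markov's inequality, the best of $\lceil\log_2(2/\delta)\rceil$ independent sketches has gap at most $\frac\varepsilon2\operatorname{tr}D$, except with probability $\delta/2$. In that case $\operatorname{tr}D\le2\,\mathrm{SDP}(A)$.

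Thus, within the cost bounds of Proposition 5 and with probability at least $1-\delta$, we obtain
$$\sigma\in\mathcal M_{\lceil16/\varepsilon\rceil},\qquad D\succeq A,\qquad\operatorname{tr}D-f_A(\sigma)\le\varepsilon\,\mathrm{SDP}(A).\tag{15}$$

**Step 2: normalizing a general $A$.** Adding the same diagonal matrix to $A$ and $D$ changes neither the range nor the gap. So we may replace $A$ by $A-\operatorname{Diag}(A\mathbf 1)$.

Let $a$ be the largest absolute value of an off-diagonal entry. The feasible points $I\pm(e_ie_j^\top+e_je_i^\top)$ show that $\mathrm{Rg}(A)\ge4a$. The rows of $A$ now sum to zero, so $\|A\|\le2na\le n\,\mathrm{Rg}(A)$.

Draw $g\sim N(0,I)$, and put $\alpha=4\|Ag\|/\delta$ and $\kappa=(4n/\delta)^{3/2}$. Fix a top unit singular vector $u$ of $A$. With probability at least $1-\delta/2$, both $|\langle u,g\rangle|\ge\delta/4$ and $\|g\|^2\le4n/\delta$. On this event,
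$$\|A\|\le\alpha\le\kappa\,\mathrm{Rg}(A).$$
If $\alpha=0$, then $A=0$ and the problem is trivial. Otherwise divide $A$ by $\alpha$. Writing $\Delta=\mathrm{Rg}(A)$, we now have $\|A\|\le1$ and $1/\kappa\le\Delta\le2n$. Put $\nu=1/(n\kappa)$.

**Step 3: alternating between $A$ and $-A$.** Let $C\in\{A,-A\}$. Suppose we have a diagonal $D\succeq-C$ whose *excess* $h=\operatorname{tr}D-\mathrm{SDP}(-C)$ is at most $6n$. Then $P=C+D+\nu I$ satisfies $P\succeq\nu I$ and
$$\|P\|\le\operatorname{tr}P\le\mathrm{SDP}(P)=\Delta+h+n\nu\le2\Delta+h\le10n.$$
Apply (15) to $P/(10n)$, with $\eta=\nu/(10n)$ and accuracy $\varepsilon'$. After rescaling, this gives $\sigma$ and a diagonal $D_1\succeq P$. The matrix $D'=D_1-D-\nu I$ satisfies
$$D'\succeq C,\qquad\operatorname{tr}D'-\mathrm{SDP}(C)\le\operatorname{tr}D'-f_C(\sigma)\le\varepsilon'(2\Delta+h).\tag{16}$$

Start with $C=A$ and $D=I$, whose excess is at most $2n$. Repeat this step with $\varepsilon'=1/2$, each time replacing $(C,D)$ by $(-C,D')$. By (16), the excess after $j$ steps is at most $2\Delta+2n2^{-j}\le6n$.

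After an even number $j\ge\log_2(2n\kappa)$ of steps, we have $C=A$ and $h\le3\Delta$. One more step, with $\varepsilon'=\varepsilon/5$, gives gap at most $\varepsilon\Delta$ in rank $\lceil80/\varepsilon\rceil$.

There are $O(L)$ calls to (15), and we split the remaining failure probability $\delta/2$ equally among them. Each call then has $\ell=O(L)$. This proves Theorem 1. $\square$

*Proof of Corollary 2.* Apply Theorem 1 with $\varepsilon=1/(4r)$, and call the resulting factor $Z$. Its rows are unit vectors, so
$$F_A(Z)\ge f_A(Z)\ge\big(1-\tfrac1{4r}\big)\mathrm{SDP}(A).$$
Apply Lemma 4 with a Gaussian $\Omega$ having $r$ columns. The nonnegative deficit $\mathrm{SDP}(A)-f_A(\sigma(Z\Omega))$ has mean at most $\frac3{4r}\mathrm{SDP}(A)$. It is therefore at most $\mathrm{SDP}(A)/r$ with probability at least $1/4$. Keep the best of logarithmically many trials, each of cost $O(nr^2+mr)$. $\square$

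## 6. The lower bound

We prove Theorem 3. Notation in this section is independent of Sections 3–5.

Step 2 below is a standard conditioning argument for matrix–vector lower bounds; compare [17, 18]. The asymptotic SDP value of a Gaussian matrix is due to Montanari and Sen [19]. The functional in Step 3 also appears in the rank bounds of Bhardwaj and Narayanan [20]. Step 4 is in the spirit of the Haagerup–de la Harpe bound for nilpotent contractions [21].

We may assume that $1\le q\le\varepsilon^{-3/2}$ and that the output always lies in $\mathcal E_n$. All implied constants are absolute. Call an event *likely* if its probability tends to $1$ as $\varepsilon\to0$, uniformly in $n\ge\varepsilon^{-6}$ and in the algorithm.

Let $W$ be a GOE matrix. It is symmetric, with independent entries $N(0,1/n)$ above the diagonal and $N(0,2/n)$ on it. The input is $A=3I+W$. We use the following standard facts [22, 23].

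- It is likely that $\|W\|\le3$, and hence that $A\succeq0$.
- A $\beta$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ with probability at most $e^{-t^2/(2\beta^2)}$.
- An $n\times q$ matrix with independent $N(0,1/n)$ entries has norm greater than $1+\sqrt{q/n}+t$ with probability at most $e^{-nt^2/2}$.
- The eigenvalues of $W$ have the same law as those of a symmetric tridiagonal matrix with independent entries: $N(0,2/n)$ on the diagonal, and $\chi_{n-j}/\sqrt n$ in position $(j,j+1)$.

**Step 1: the optimum is large.** Put $k=\lceil1/\varepsilon\rceil$ and $p=\lceil\varepsilon^{-3/2}\rceil$. For $j\le p$,
$$\mathbb E(\chi_{n-j}/\sqrt n-1)^2\le\mathbb E(\chi_{n-j}^2/n-1)^2\le3/n.$$
Compare the leading $p\times p$ block of the tridiagonal matrix with the adjacency matrix of a path. Their expected squared Frobenius distance is at most $8p/n=o(\varepsilon^2)$. By interlacing and Weyl's inequality, it is likely that the $k$th largest eigenvalue $\lambda$ of $A$ satisfies
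$$\lambda\ge3+2\cos\frac{\pi k}{p+1}-\varepsilon=5-O(\varepsilon).$$

Let the columns of $U\in\mathbb R^{n\times k}$ be the top $k$ orthonormal eigenvectors of $A$, with diagonal eigenvalue matrix $\Lambda$. Their span is uniformly distributed. So $\xi_i=n\|U_i\|^2/k$ has mean $1$ and second moment $\frac{n(k+2)}{k(n+2)}\le1+2/k$.

The average $u=\frac1n\sum_i\sqrt{\xi_i}$ is always at most $1$, and $\mathbb Eu\ge1-\varepsilon$ by (1). Hence $u\ge1-100\varepsilon$ with probability at least $0.99$.

When $A\succeq0$, Lemma 4 with $Z=U\Lambda^{-1}$ gives
$$\mathrm{SDP}(A)\ge\sup_{c>0}\big(2cu\sqrt{nk}-c^2k/\lambda\big)=\lambda u^2n.$$
Since $\langle A,X\rangle=3n+\langle W,X\rangle$, for small $\varepsilon$ the output satisfies, with probability at least $1/2$,
$$\langle W,X\rangle\ge(2-O(\varepsilon))n.\tag{17}$$

**Step 2: what the algorithm sees.** Condition on the algorithm's random seed. We may assume that it makes exactly $q$ orthonormal queries $v_1,\dots,v_q$ and receives $Wv_j$. Put
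$$P_j=I-\sum_{i\le j}v_iv_i^\top,\qquad a_j=v_j^\top Wv_j,\qquad h_j=P_jWv_j.$$
We claim that, given the first $j$ answers, $P_jWP_j$ is distributed as $P_jW'P_j$ for an independent copy $W'$ of $W$.

Assume this for $j-1$. By rotation invariance, the blocks $a_j$, $h_j$ and $P_jWP_j$ are conditionally independent. Their laws are $N(0,2/n)$, $N(0,P_j/n)$ and that of $P_jW'P_j$. The only new information in the $j$th answer is $(a_j,h_j)$, so the claim follows by induction.

With $V=[v_1,\dots,v_q]$ and $H=[h_1,\dots,h_q]$, we get
$$W=V\operatorname{Diag}(a)V^\top+VH^\top+HV^\top+P_qWP_q.\tag{18}$$
The matrix $V^\top H$ is strictly lower triangular.

Let $\Gamma$ be an upper triangular $q\times q$ matrix with fresh independent $N(0,1/n)$ entries, and put $G=H+V\Gamma$. Given the earlier answers and the earlier columns of $\Gamma$, each column of $G$ has law $N(0,I/n)$. So $G$ has independent $N(0,1/n)$ entries.

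We have $\mathbb E\|\Gamma\|_F^2\le\varepsilon^3$ and $\mathbb E\|a\|^2=2q/n$. Given all answers, $\langle P_qWP_q,X\rangle/n$ is a centered Gaussian of variance at most $2/n$. It is therefore likely that
$$\|a\|\le\varepsilon,\quad\|G-H\|\le\varepsilon,\quad\|G\|\le1+\varepsilon,\quad\langle P_qWP_q,X\rangle\le\varepsilon n.\tag{19}$$

We need one more likely event. Let $\gamma_i\sim N(0,I_q)$ be the rows of $\sqrt n\,G$. For $M\in\mathbb R^{q\times q}$ with $\|M\|_F\le1$, put
$$\psi(M)=\frac1n\sum_i\|M\gamma_i\|.$$
For fixed $M$, this is an $n^{-1/2}$-Lipschitz function of $(\gamma_i)$. In the Frobenius norm on $M$, the function $\psi$ is $\|G\|$-Lipschitz and its mean is $1$-Lipschitz.

Take an $\varepsilon$-net of the Frobenius unit ball, of size at most $(3/\varepsilon)^{q^2}$. Since $(3/\varepsilon)^{q^2}e^{-n\varepsilon^2/2}=o(1)$, it is likely that
$$\psi(M)\le\mathbb E_\gamma\|M\gamma\|+4\varepsilon\qquad\text{for all }\|M\|_F\le1,\tag{20}$$
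where $\gamma\sim N(0,I_q)$.

Fix an outcome in which (17), (19) and (20) all hold. Put
$$S=(X/n)^{1/2},\qquad C=V^\top S,\qquad\Sigma=CC^\top.$$
Every row of $S$ has norm $n^{-1/2}$, and $\|C\|_F\le\|S\|_F=1$. By (17)–(19), $\langle S,HC\rangle\ge1-O(\varepsilon)$. Since $\|H\|\le1+2\varepsilon$, it follows that
$$\|C\|_F\ge1-O(\varepsilon),\qquad\|S-HC\|_F^2=O(\varepsilon),\qquad\langle S,GC\rangle\ge1-O(\varepsilon).\tag{21}$$

**Step 3: the diagonal constraints force $\Sigma$ to be spread out.** Cauchy–Schwarz in each row gives $\langle S,GC\rangle\le\psi(\Sigma^{1/2})$. Let $\xi=\gamma^\top\Sigma\gamma$ for a fresh $\gamma\sim N(0,I_q)$. By (20) and (21), $\mathbb E\sqrt\xi\ge1-O(\varepsilon)$. Since $\mathbb E\xi\le1$, we get
$$\mathbb E(\sqrt\xi-1)^2=O(\varepsilon).$$

The moments of a Gaussian quadratic form satisfy $\operatorname{Var}\xi=2\|\Sigma\|_F^2$, so $\mathbb E\xi^2\le3$, and
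$$\mathbb E(\xi-\mathbb E\xi)^4=48\operatorname{tr}\Sigma^4+12\|\Sigma\|_F^4\le60\|\Sigma\|_F^4.$$
Hölder's inequality with exponents $2,4,4$ now gives
$$2\|\Sigma\|_F^2=\mathbb E\big[(\sqrt\xi-1)(\sqrt\xi+1)(\xi-\mathbb E\xi)\big]\le O(\sqrt\varepsilon)\,\|\Sigma\|_F.$$
Hence
$$\|\Sigma\|_F=O(\sqrt\varepsilon).\tag{22}$$

**Step 4: a nilpotent contraction has few nearly fixed directions.** The matrix $J=V^\top H/(1+2\varepsilon)$ is strictly lower triangular, and $\|J\|\le1$. By (21), there is an absolute constant $c_1$ such that
$$\|C-JC\|_F\le\|V^\top(S-HC)\|_F+2\varepsilon\le c_1\sqrt\varepsilon.$$
Put $\beta=4c_1\sqrt\varepsilon$ and $R=(I+(I-J)/\beta)^{-1}$. If $w=Rx$, then
$$\langle x,Rx\rangle=\|w\|^2+\beta^{-1}\langle(I-J)w,w\rangle\ge\|Rx\|^2.$$
This shows that $\|R\|\le1$. Summing over a basis and using triangularity, we also get
$$\|R\|_F^2\le\operatorname{tr}R=\frac{q\beta}{1+\beta}\le q\beta.$$

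Since $I-R=R(I-J)/\beta$, we have $\|C-RC\|_F\le1/4$. For small $\varepsilon$, (21) and (22) now yield
$$\frac12\le\langle C,RC\rangle=\langle R,\Sigma\rangle\le\|R\|_F\|\Sigma\|_F=O\big(\sqrt{q\,\varepsilon^{3/2}}\big).$$
Therefore $q=\Omega(\varepsilon^{-3/2})$. $\square$
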